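\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\wt}{\widetilde}
\newcommand{\bs}{\boldsymbol s}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The cubic moment of symmetric square $L$-functions]
{A summation formula for $\GL_3\times\Sym^2$ and the secondary term in the
cubic moment of symmetric square $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an exact summation formula for the geometric side of the Petersson and
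Kuznetsov formulae weighted by $L(s,F\times\Sym^2f)$, where $F$ is an
automorphic form on $\GL_3$. We deduce that the cubic moment of
$L(\frac12,\Sym^2f)$ has a secondary term, with coefficient an explicit multiple
of $\zeta(\frac12)^7$, whose order is the $\frac34$-th power of the size of the
family. The remaining error is of square-root size. For cuspidal $F$ we evaluate
the first moment of $L(\frac12,F\times\Sym^2f)$ to the same precision, and the
secondary term is a multiple of $\zeta(\frac12)L(\frac12,\Sym^2\wt F)$.
\end{abstract}

\maketitle

\section{Introduction}

At its point of discontinuity, the integral of Weber and Schafheitlin reduces to
a quotient of gamma functions,
\begin{equation}\label{WS}
\int_0^\infty J_\nu(4\pi x)e(-2x)x^{u-1}dx
=\frac{e^{-\frac12\pi i(u+\nu)}\,\Gamma(\frac12-u)\Gamma(\nu+u)}
{\sqrt\pi\,(8\pi)^u\,\Gamma(1+\nu-u)},
\end{equation}
where $-\Re\nu<\Re u<\frac12$ and $e(x)=e^{2\pi ix}$. Qi found the complex
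analogue \cite[Corollary 1.2]{Qi} while extending to all number fields the work
of Venkatesh \cite{Ve} on Beyond Endoscopy for $\Sym^2$. The method of Beyond
Endoscopy is to weight a trace formula by an $L$-function and to transform the
geometric side until the term responsible for the poles can be seen. For
$L(s,\Sym^2f)$ the transformation is Poisson summation.

In this paper we find such a transformation for the $L$-functions
$L(s,F\times\Sym^2f)$ of degree nine. It rests on a $p$-adic counterpart of
\eqref{WS}. The term that emerges is a multiple of $L(s,\Sym^2\wt F)$, whose pole
at $s=1$ detects the symmetric square lifts. At $s=\frac12$ the same term gives a
contribution to the moment which the standard conjectures do not predict.

\subsection{The cubic moment}

\subsubsection*{The two families}

Let $\mathscr F_1$ be the family of holomorphic Hecke cusp forms for $\SL_2(\Z)$,
and put $\kappa_f=k-1$ if $f$ has weight $k$. Let $\mathscr F_0$ be the family of
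Hecke--Maass cusp forms for $\SL_2(\Z)$, and define $\kappa_f>0$ so that the
Laplace eigenvalue is $(1+\kappa_f^2)/4$. Let $E_\kappa$ be the Eisenstein series
with Hecke eigenvalues $\sum_{ab=n}(a/b)^{i\kappa/2}$. For $\delta\in\{0,1\}$,
$h\in C_c^\infty(\R_+)$ and large $K$, the harmonic average of a quantity $X(f)$ is
\begin{equation*}
\mathscr A_\delta(X;h)=\sum_{f\in\mathscr F_\delta}
\frac{2\pi^2h(\kappa_f/K)X(f)}{\kappa_fL(1,\Sym^2f)}
+(1-\delta)\pi\int_0^\infty
\frac{h(\kappa/K)X(E_\kappa)}{\kappa|\zeta(1+i\kappa)|^2}d\kappa .
\end{equation*}
There are about $K^2$ forms here, each weighted by about $1/K$. Thus main terms
have size $K$, and an error $O(K^\varepsilon)$ amounts to square-root cancellation.

\subsubsection*{Earlier results}

Das and Khan \cite{DK} proved an asymptotic formula for
$\mathscr A_1(L(\frac12,\Sym^2f)^3;h)$ with error $O(K^{1/2+\varepsilon})$.
Balkanova and Frolenkov \cite{BF1,BF2} recently obtained the same error by another
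method. They also treated Maass forms in short intervals, with an error that
approaches the same strength for the longest intervals.

The strong form of the moment conjectures of \cite{CFKRS} would give the error
$O(K^\varepsilon)$. For the cubic moment of the standard $L$-functions of Maass
forms, square-root cancellation was proven by Qi \cite{Qi2}. For quadratic
Dirichlet $L$-functions of conductor up to $X$, on the other hand, the cubic
moment contains a term of order $X^{3/4}$. This was conjectured by Diaconu,
Goldfeld and Hoffstein \cite{DGH}, made explicit by Zhang \cite{Zh}, and proven by
Diaconu and Whitehead \cite{DW} using multiple Dirichlet series. We shall see that
symmetric square $L$-functions behave like the second family.

\subsection{Main theorems}

Throughout, $F$ is either a Hecke--Maass cusp form for $\SL_3(\Z)$, or the
Eisenstein series with $L(s,F)=\prod_j\zeta(s+\mu_j)$, where the $\mu_j$ are
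distinct and $|\mu_j|\leqslant\frac1{10}$. In both cases the gamma factor of
$L(s,F)$ is $\prod_j\Gamma_\R(s+\mu_j)$, with $\mu_1+\mu_2+\mu_3=0$ and
$\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. We write $\wt F$ for the dual of $F$, and
\[
s_j=s+\mu_j,\qquad \sigma=\Re s,\qquad
\wt\phi(u)=\int_0^\infty\phi(x)x^{u-1}dx .
\]
In the Eisenstein case we identify the pair $(s,F)$ with the triple
$\bs=(s_1,s_2,s_3)$, and $\bs^{(j)}$ is the triple in which $s_j$ is replaced by
$1-s_j$. Put
\[
Z(s,F)=L(2s,\Sym^2F)\,\zeta(3s)/\zeta(6s).
\]

\subsubsection*{The summation formula}

Let $A(m,n)$ be the Hecke eigenvalues of $F$, so that
$L(s,F)=\sum A(m,1)m^{-s}$. Expanding each Euler factor in the polynomials
$\lambda_f(p^{2k})$, we obtain coefficients $B(n)$, depending only on $s$ and $F$,
such that
\begin{equation}\label{defB}
L(s,F\times\Sym^2f)=\sum_{n\geqslant1}B(n)\lambda_f(n^2).
\end{equation}
The dual side involves the coefficients and the Weyl sums
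\[
D(l)=l^{s-1}\sum_{n\geqslant1}\frac{A(n^2,l)}{n^{2s}},\qquad
W_r(l;c)=\sum_{\substack{y\bmod c\\y^2\equiv l\,(c)}}e\Big(\frac{ry}c\Big),
\]
as well as the kernels of the Vorono\"i formula for $F$,
\[
G_\pm(s)=4(2\pi)^{3s-3}\prod_j\Gamma(1-s_j)\cdot
\Big(\prod_j\sin\frac{\pi s_j}2\mp i\prod_j\cos\frac{\pi s_j}2\Big).
\]

\begin{thm}\label{thm:sum}
Let $\sigma\geqslant10$ and $\eta=\pm1$. Let $\phi$ be smooth on $\R_+$, with
$x^j\phi^{(j)}(x)\ll_{j,A}\min(x^A,1)$ for all $j,A\geqslant0$. Define
\[
\phi_\pm(b)=\frac1{2\pi i}\int_{(-\sigma-1)}\wt\phi(u)G_\pm(s+u)b^udu .
\]
Then
\begin{equation}\label{summation}
\begin{split}
\sum_{n,c\geqslant1}&B(n)\frac{S(n^2,1;c)}c\,
e\Big(\frac{2\eta n}c\Big)\phi\Big(\frac nc\Big)
=\sum_{j=1}^3\frac{\zeta(2s_j-1)}{\zeta(2-2s_j)}Z(\bs^{(j)})\wt\phi(1-s_j)\\
&+\sum_\pm\sum_{l,r,c\geqslant1}\frac{D(l)W_r(\pm l;c)}{r\,c^{3s-1}}\,
\phi_{\pm\eta}\Big(\frac{lr^2}{c^2}\Big),
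\end{split}
\end{equation}
where the sum over $j$ is omitted if $F$ is cuspidal.
\end{thm}

The modulus $c$ on the right is free of coprimality and congruence conditions. For
this reason only the spectrum of $\SL_2(\Z)$ enters our estimates, and nothing is
lost to exceptional eigenvalues.

\subsubsection*{The secondary term}

Define
\[
g(s,F)=(2\pi)^{-3s}\prod_j\Gamma_\R(s_j+\delta),\qquad
\mathscr Z(s,F;x)=x^{3s}g(s,F)Z(s,F).
\]
The recipe of \cite{CFKRS} leads to the main term
\begin{equation}\label{recipe}
\mathscr P(s,F;x)=\frac1{x^{3s}g(s,F)}\sum_{(s',F')}\mathscr Z(s',F';x).
\end{equation}
For cuspidal $F$ the sum is over $(s,F)$ and $(1-s,\wt F)$. In the Eisenstein case
it is over the eight triples with $s_j'\in\{s_j,1-s_j\}$. By symmetry the poles of
the summands near the center cancel (compare \cite[\S2.5]{CFKRS}). In the
Eisenstein case the value at $\bs=(\frac12,\frac12,\frac12)$ is a polynomial
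$P_\delta(\log x)$ of degree six.

\begin{thm}\label{thm:cubic}
For $\delta\in\{0,1\}$ and every $\varepsilon>0$,
\begin{equation*}
\mathscr A_\delta\big(L(\tfrac12,\Sym^2f)^3;h\big)
=\frac K2\int_0^\infty h(y)P_\delta(\log Ky)\,dy
+c_\delta\,\wt h(\tfrac12)\sqrt K+O_{h,\varepsilon}(K^\varepsilon),
\end{equation*}
where
\[
c_1=\frac{6\,\Gamma(\frac14)^4\,\zeta(\frac12)^7}{\pi^{5/2}},\qquad
c_0=\frac3{\sqrt2}\,c_1 .
\]
\end{thm}

Since $c_\delta\neq0$, the exponent $\frac12$ of Das and Khan cannot be lowered,
and the moment conjecture with a square-root error term is false for both
families. For $\delta=0$ the Eisenstein series contribute $O(K^{1/4+\varepsilon})$,
by the bound $T^{5/4+\varepsilon}$ for the sixth moment of $\zeta$ that follows
from \cite{HB}. So the secondary term comes from the cusp forms.

\subsection{Application to $\GL_3\times\GL_3$}

The constants $c_\delta$ are the central values of
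\begin{equation}\label{defC}
C(s,F)=\frac{8^s}{\sqrt\pi}\,t_\delta(s,F)\,\Gamma\Big(\frac{3s-1}2\Big)
\prod_j\Gamma\Big(\frac s2-\mu_j\Big)\cdot
\frac{\zeta(3s-1)L(s,\Sym^2\wt F)}{\zeta(2)},
\end{equation}
where
\[
t_1(s,F)=\prod_j\cos\frac{\pi s_j}2,\qquad t_0(s,F)=\frac14\sum_j\sin\pi s_j .
\]

\begin{thm}\label{thm:cusp}
Let $F$ be a Hecke--Maass cusp form for $\SL_3(\Z)$. Then
\begin{equation*}
\begin{split}
\mathscr A_\delta\big(L(\tfrac12,F\times\Sym^2f);h\big)
={}&\frac K2\int_0^\infty h(y)\mathscr P(\tfrac12,F;Ky)\,dy\\
&+C(\tfrac12,F)\,\wt h(\tfrac12)\sqrt K+O_{F,h,\varepsilon}(K^\varepsilon).
\end{split}
\end{equation*}
\end{thm}

If $F$ is self-dual, then $\mathscr P(\frac12,F;x)$ is linear in $\log x$, with
non-zero slope
$3\zeta(\frac32)\zeta(3)^{-1}\operatorname{Res}_{s=1}L(s,\Sym^2F)$. This gives the
following corollary.

\begin{cor}
Let $F$ be a self-dual Hecke--Maass cusp form for $\SL_3(\Z)$. For every large $K$
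there is a holomorphic Hecke cusp form $f$ for $\SL_2(\Z)$, of weight between $K$
and $2K$, such that $L(\frac12,F\times\Sym^2f)\neq0$.
\end{cor}

\begin{rem}
If $F=\Sym^2f$, then $L(s,F\times\Sym^2f)=L(s,\Sym^2F)L(s,\Sym^2f)$. Hence the last
fraction in \eqref{defC} has the same residue at $s=1$ as
$L(s,F\times\Sym^2f)/L(1,\Sym^2f)$. In this sense the secondary term is the one
that Beyond Endoscopy looks for. We do not claim to evaluate the Beyond Endoscopy
limit for a fixed test function. Theorem \ref{thm:sum} does not use the automorphy
of $\Sym^2f$, but the passage to the central point does.
\end{rem}

We prove Theorem \ref{thm:sum} by writing each side as a sum over $\Q^\times$ of a
product of local functions and comparing their Mellin transforms. This point of
view is taken from the work of Sakellaridis \cite{Sa}. The secondary term comes
from the terms of \eqref{summation} in which $l$ is a square, because the sums
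$W_r(l;c)$ then have a non-zero mean in $c$.

\section{Preliminaries}

\subsection{$L$-functions}\label{sec:L}

The Satake parameters of $F$ satisfy $\alpha_1(p)\alpha_2(p)\alpha_3(p)=1$ and
$|\alpha_j(p)|^{\pm1}\leqslant p^{1/2}$, and we have $|\Re\mu_j|<\frac12$. Let
$\mathsf s_{(a,b,c)}$ be the Schur function, defined for all integral triples by
Weyl's character formula. Then $A(p^a,p^b)=\mathsf s_{(a,0,-b)}(\alpha(p))$, so
that
\begin{equation}\label{boundD}
D(l)\ll l^{\sigma-1/2+\varepsilon}\qquad(\sigma\geqslant10).
\end{equation}
For a primitive character $\chi$ modulo $q$ we have (see \cite[Chapter 7]{Go})
\begin{equation}\label{twistFE}
L(s,F\times\chi)=\tau(\chi)^3q^{-3s}\big(G_-(s)+\chi(-1)G_+(s)\big)
L(1-s,\wt F\times\overline\chi).
\end{equation}

The function
$\Lambda(s,\Sym^2F)=\prod_{i\leqslant j}\Gamma_\R(s+\mu_i+\mu_j)\,L(s,\Sym^2F)$
equals $\Lambda(1-s,\Sym^2\wt F)$ and is bounded in vertical strips away from its
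poles. For cuspidal $F$ it is entire unless $F$ is self-dual, in which case its
only poles are simple ones at $0$ and $1$. See \cite{Sh,BG,GS,Gr}.

By \cite{GJ,JPSS}, the function
$\Lambda(s,F\times\Sym^2f)=L_\infty(s,F;\kappa_f)L(s,F\times\Sym^2f)$ satisfies
\begin{equation}\label{RSFE}
\Lambda(s,F\times\Sym^2f)=\Lambda(1-s,\wt F\times\Sym^2f),
\end{equation}
where, with $\Gamma_{\mathbb C}(s)=2(2\pi)^{-s}\Gamma(s)$,
\[
L_\infty(s,F;\kappa)=
\begin{cases}
\prod_j\Gamma_\R(s_j+1)\Gamma_{\mathbb C}(s_j+\kappa),&\delta=1,\\
\prod_j\Gamma_\R(s_j)\Gamma_\R(s_j+i\kappa)\Gamma_\R(s_j-i\kappa),&\delta=0.
\end{cases}
\]
For cuspidal $f$ with $\kappa_f$ large in terms of $F$, it is entire and bounded
in vertical strips. Stirling's formula gives
\begin{equation}\label{stirling}
L_\infty(s,F;\kappa)=c(\kappa)\,\kappa^{3s}g(s,F)
\big(1+O(|\kappa|^{-1+\varepsilon})\big)
\end{equation}
for $|s|\ll\log|\kappa|$ and $|\arg\kappa|\leqslant\frac1{10}$, where $c(\kappa)$
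is independent of $s$ and $F$.

\begin{lem}\label{lem:sym}
The function $g(s,F)C(s,F)$ has finitely many poles, grows at most exponentially
in vertical strips, and is invariant under $(s,F)\mapsto(1-s,\wt F)$.
\end{lem}

\begin{proof}
The gamma factor of $\Sym^2\wt F$ is $\prod_j\Gamma_\R(s-2\mu_j)\Gamma_\R(s_j)$.
With $\xi=\Gamma_\R\zeta$, it follows that
\[
g(s,F)C(s,F)=\frac{\xi(3s-1)\Lambda(s,\Sym^2\wt F)}{\pi\zeta(2)}\cdot
t_\delta(s,F)\prod_j\frac{\Gamma_\R(s_j+\delta)}{\Gamma_\R(s_j)} .
\]
The first factor is invariant. For $\delta=0$ the second is
$\frac14\sum_j\sin\pi s_j$. For $\delta=1$ it is
$\prod_j(\Gamma_\R(s_j)\Gamma_\R(1-s_j))^{-1}$, by the reflection formula. Both are
entire and invariant.
\end{proof}

\subsection{The trace formulae}

From now on all test functions $h$ are supported in a fixed compact subset of
$\R_+$, and implied constants depend on $h$ only through a factor $\|h\|_{C^N}$,
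for some $N$. Define
\[
V_\eta(x;h)=\frac{e(\eta/8)}{\sqrt{8x}}\int_0^\infty h(y)
\exp\Big(\frac{(2\delta-1)\eta\,iy^2}{8\pi x}\Big)dy .
\]
Integration by parts shows that $V_\eta$ satisfies the conditions on $\phi$ in
Theorem \ref{thm:sum}. By the gamma integral and analytic continuation, for
$\Re u<\frac12$ we have
\begin{equation}\label{mellinV}
\wt V_\eta(u;h)=\sqrt\pi\,(8\pi)^{-u}\Gamma(\tfrac12-u)\,
e^{\eta i\vartheta(u)}\,\wt h(2u),\qquad
\vartheta(u)=\begin{cases}\frac\pi2(1-u),&\delta=1,\\ \frac\pi2u,&\delta=0.\end{cases}
\end{equation}
For $\delta=1$ this is the asymptotic form of \eqref{WS} averaged over the order.

\begin{lem}\label{lem:trace}
For each $A>0$ there is a finite sum
$h^*=h+\sum_{j\geqslant1}K^{-2j}\mathrm D_jh$, in which the $\mathrm D_j$ are fixed
differential operators with polynomial coefficients, such that
\begin{equation*}
\begin{split}
\mathscr A_\delta(\lambda_f(n^2);h)={}&\frac K2\wt h(1)\mathbf 1_{n=1}\\
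&+\sum_{\eta=\pm1}\sum_{c\geqslant1}\frac{S(n^2,1;c)}c\,
e\Big(\frac{2\eta n}c\Big)V_\eta\Big(\frac n{cK^2};h^*\Big)+O(n^2K^{-A}).
\end{split}
\end{equation*}
\end{lem}

\begin{proof}
We apply the Petersson or the Kuznetsov formula \cite[Chapters 14, 16]{IK}. In the
second case the test function $\pi^2h(|\kappa|/K)/|\kappa|$ is not holomorphic. We
convolve it with a fixed even Schwartz function whose Fourier transform is
compactly supported and equals $1$ near $0$. The result is admissible, and on the
real line the function and its derivatives change by
$O(K^{-A}(1+|\kappa|)^{-A})$ for every $A$. The effect on the spectral side is
therefore acceptable.

The diagonal term is $\frac12K\wt h(1)+O(K^{-A})$. The off-diagonal term is
$\sum_cc^{-1}S(n^2,1;c)\varphi(n/c)$ for a Bessel transform $\varphi$. Put
$\check h(\tau)=\int h(y)\cos(\tau y)dy$. The integral representations of Bessel
and of Mehler--Sonine give, up to $O(K^{-A})$ uniformly in $a>0$,
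\[
\varphi(a)=\int_{-\infty}^\infty K\check h(Kv)\cdot
\begin{Bmatrix}-\sin(4\pi a\cos v)\\ \cos(4\pi a\cosh v)\end{Bmatrix}dv
\qquad\text{for }\delta=\begin{Bmatrix}1\\0\end{Bmatrix}.
\]
Restrict to $|v|\leqslant1$ and substitute $\tau=2K\sin(v/2)$ or
$\tau=2K\sinh(v/2)$. Then $\cos v$ or $\cosh v$ becomes $1\mp\tau^2/2K^2$. By
Taylor's formula,
\[
K\check h(Kv)\,dv=\big((h^*)\check{\ }(\tau)+O(K^{-A}(1+|\tau|)^{-2})\big)d\tau
\]
for some $h^*$ of the stated shape. Indeed, the terms that arise are
$\tau^a\check h^{(b)}(\tau)$ with $a\equiv b\bmod2$, and these are the cosine
transforms of $\pm(y^bh)^{(a)}$. Fresnel's integral now gives
\[
\varphi(a)=\sum_\eta e(2\eta a)V_\eta(a/K^2;h^*)+O(K^{-A}).
\]
For $a\leqslant1$ we also have the standard bound $\varphi(a)\ll K^{O(1)}a^{7/8}$,
and the main term satisfies it too. As $A$ is arbitrary, the error is in fact
$O(K^{-A}\min(1,a^{3/4}))$. Weil's bound completes the proof.
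\end{proof}

We shall also use Kuznetsov's estimate for smooth sums of Kloosterman sums (see
\cite{Ku,DI}), which holds because $\SL_2(\Z)$ has no exceptional eigenvalue.
There is an absolute constant $A$ such that
\begin{equation}\label{kuz}
\sum_c\frac{S(m,n;c)}c\,U\Big(\frac cY\Big)
\ll_\varepsilon|mn|^AY^\varepsilon\|U\|_{C^A}
\end{equation}
for $mn\neq0$, $Y\geqslant1$, and smooth $U$ supported in $[\frac12,2]$.

\section{The Dirichlet series of Weyl sums}

Cancellation in sums of $W_r(l;c)$ over $c$ goes back to Hooley \cite{Ho} and
Bykovski\u\i\ \cite{By}. We need polynomial dependence on $l$ and $r$, and the main
term when $l$ is a square. We therefore give a proof, following Hooley's method.

\begin{prop}\label{prop:weyl}
Let $l\neq0$ and $r\geqslant1$. The series
$\mathscr W_r(l;w)=\sum_cW_r(l;c)c^{-w}$ continues meromorphically to
$\Re w>\frac12$. It is holomorphic there unless $l$ is a perfect square. In that
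case its only pole is a simple one at $w=1$, with residue
\[
\varrho(r)=\frac2{\zeta(2)}\sum_{d\mid r}\frac1d .
\]
Moreover $\mathscr W_r(l;w)\ll_\varepsilon(|l|r|w|)^A$ for
$\frac12+\varepsilon\leqslant\Re w\leqslant3$ and $|w-1|\geqslant\frac14$, with an
absolute constant $A$.
\end{prop}

\begin{proof}
Let $U$ be smooth and supported in $[\frac12,2]$. In this proof, $\preccurlyeq$
denotes a bound up to a factor $O((|l|r)^A\|U\|_{C^A})$. We claim that for
$N\geqslant\frac12$,
\begin{equation}\label{smoothweyl}
\sum_cW_r(l;c)U(c/N)-\mathbf 1_{l=\square}\,\varrho(r)\wt U(1)N
\preccurlyeq N^{1/2+\varepsilon}.
\end{equation}
The proposition follows on inserting $1=\int U(c/N)dN/N$, for a fixed $U$ with
$\wt U(0)=1$, and applying \eqref{smoothweyl} to $U(x)x^{-w}$. In proving
\eqref{smoothweyl} we may assume that $N>4|l|$.

Let $\Gamma=\mathrm{PSL}_2(\Z)$. Choose a smooth $\omega\geqslant0$ that equals $0$
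on $(0,\frac12]$ and $1$ on $[\frac34,\infty)$, and put
$\Omega(z)=\omega(\Im z)/\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\omega(\Im\gamma z)$.
Then $\Omega$ has bounded derivatives, equals $1$ for $\Im z\geqslant2$, and
satisfies $\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\Omega(\gamma z)=1$.

A root $y$ modulo $c$ corresponds to the $\Gamma_\infty$-class of the form
$cX^2-2yXY+dY^2$ with $y^2-cd=l$. Attach to it the point $z=(y+i)/c$ and insert the
partition of unity. Write
$\gamma=\big(\begin{smallmatrix}\beta&*\\ \alpha&-a\end{smallmatrix}\big)$, and let
$Q=mX^2+2bXY+m'Y^2$ be the composite of our form with $\gamma^{-1}$. The sum now
runs over the forms $Q$ modulo $\Gamma_\infty$ with $b^2-mm'=l$, and over the
coprime pairs $\pm(\beta,\alpha)$. With $t=\alpha y-ac$ we have
\[
c=Q(\beta,\alpha),\qquad t=m\beta+b\alpha,\qquad mc=t^2-l\alpha^2,\qquad
\Im\gamma z=\frac c{t^2+\alpha^2}.
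\]
On the support of the weight $H(\alpha,\beta)=U(c/N)\Omega(\gamma z)$ we have
$t^2+\alpha^2\leqslant2c$. Hence $|m|\leqslant2|l|$, and there are $O(l^2)$ forms
$Q$. Also $\alpha\neq0$, since otherwise $c=m$. Take $\alpha>0$. Then
\[
\gamma z=\frac\beta\alpha-\frac c{\alpha(t+i\alpha)},\qquad
\frac yc\equiv-\frac{\overline\beta}\alpha+\frac t{c\alpha}\pmod 1 .
\]

If $m\neq0$, choose $|b|\leqslant|m|$. Then $t^2+\alpha^2\geqslant c/|l|$ and
\[
\gamma z=-\frac bm+\frac{l\alpha+it}{m(t+i\alpha)} .
\]
If $m=0$, then $l=k^2$ with $k\geqslant1$, and the classes are given by $b=\pm k$
and $0\leqslant m'<2k$. In this case $t=b\alpha$, $c=\alpha(2b\beta+m'\alpha)$ and
\[
\gamma z=-\frac{m'}{2b}+\frac c{\alpha^2}\Big(\frac1{2b}-\frac1{b+i}\Big).
\]
In particular $\Omega(\gamma z)=1$ for $\alpha^2\leqslant N/(4+4k^2)$.

Restrict $\alpha$ smoothly to a dyadic range $\alpha\asymp Y\ll\sqrt N$. Put
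$Y'=\sqrt N$ if $m\neq0$ and $Y'=N/Y$ if $m=0$, so that $Y'\gg Y$. The formulae
above show that $H$ is supported in $|\beta|\ll Y'$, and that
$(Y\partial_\alpha)^i(Y'\partial_\beta)^jH\preccurlyeq1$ for bounded $i,j$. In
either case, replacing $e(rt/c\alpha)$ by $1$ costs $\preccurlyeq\log N$ in total.
Poisson summation gives
\[
\sum_{(\beta,\alpha)=1}e\Big(-\frac{r\overline\beta}\alpha\Big)H(\alpha,\beta)
=\sum_{n\in\Z}\frac{S(-r,n;\alpha)}\alpha
\int H(\alpha,\beta)e\Big(-\frac{n\beta}\alpha\Big)d\beta .
\]
For $n\neq0$, the integral and its derivatives $(Y\partial_\alpha)^i$ are
$\preccurlyeq Y'(|n|Y'/Y)^{-j}$ for any fixed $j$. By \eqref{kuz}, these terms
contribute $\preccurlyeq N^{1/2+\varepsilon}$.

For $n=0$ we have $|S(-r,0;\alpha)|\leqslant r$. Hence the forms with $m\neq0$, and
the terms with $m=0$ and $\alpha^2>N/(4+4k^2)$, contribute
$\preccurlyeq\sqrt N\log N$. For the remaining terms the integral equals
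$\wt U(1)N/2k\alpha$. There are $4k$ forms with $m=0$, and
$\sum_\alpha S(-r,0;\alpha)\alpha^{-2}=\frac12\varrho(r)$. Completing the sum over
$\alpha$ costs $\preccurlyeq\sqrt N$, and \eqref{smoothweyl} follows.
\end{proof}

\section{Proof of Theorem \ref{thm:sum}}

\subsection{The local functions}

Fix a prime $p$, and let $v$ be the valuation on $\Q_p$. Let $\psi=\psi_p$ be the
character $e(\{\cdot\}_p)$, so that $\prod_p\psi_p(x)=e(x)$ for $x\in\Q$. The
measures $dx$ and $d^\times x=\frac p{p-1}dx/|x|$ give $\Z_p$ and $\Z_p^\times$
volume one. Put $x_j=\alpha_j(p)p^{-s}$, let $e_1,e_2,e_3$ be the elementary
symmetric functions of the $x_j$, and set
\[
P(T)=\prod_j(1-x_jT),\qquad Q(T)=\prod_j(1-T/x_j),\qquad
\Delta=\prod_{i\leqslant j}(1-x_ix_j).
\]
Note that $e_3=p^{-3s}$. In partial fraction expansions we assume that the $x_j$
are distinct; the general case follows by continuity.

If $f$ has Satake parameters $z^{\pm1/2}$, then
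$\lambda_f(p^{2k})=\sum_{|j|\leqslant k}z^j$, and the Euler factor in \eqref{defB}
is $1/(P(z)P(1)P(1/z))$. Hence $B(n)=\prod_pB_{v_p(n)}$, where $B_k$ is the $k$-th
Laurent coefficient of this function minus the $(k+1)$-st. By the residue theorem,
with $\{i,j,l\}=\{1,2,3\}$,
\begin{equation*}
\begin{split}
\Delta B_k&=\sum_i\frac{x_i^k(1+x_j)(1+x_l)(1-x_jx_l)}{(1-x_j/x_i)(1-x_l/x_i)}\\
&=(\mathsf s_{(k,0,0)}+\mathsf s_{(k,1,0)}-\mathsf s_{(k,2,1)}
-\mathsf s_{(k,2,2)})(x).
\end{split}
\end{equation*}
We use this formula for $k=-1$ as well. Then
\begin{equation}\label{B01}
\Delta B_0=-\Delta B_{-1}=1+e_3,\qquad \Delta B_1=e_1+e_2,
\end{equation}
and $B_k=e_1B_{k-1}-e_2B_{k-2}+e_3B_{k-3}$ for $k\geqslant2$. In particular
\begin{equation}\label{boundB}
B(1)=Z(s,F),\qquad B(n)\ll n^{1/2-\sigma+\varepsilon}.
\end{equation}

For $a\in\Q_p^\times$ define
\[
\Phi_p(a)=
\begin{cases}
B_{v(a)}-B_{v(a)+1}/p,&v(a)\geqslant0,\\[2pt]
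B_0\int_{\Z_p^\times}\psi\big(a(1+x)^2/x\big)dx,&v(a)<0.
\end{cases}
\]
Let $(n,c)=1$. Then $S(d^2n^2,1;dc)$ vanishes unless $(d,c)=1$, in which case it
equals $\mu(d)S(n,n;c)$. Therefore $\Phi=\prod_p\Phi_p$ satisfies
\begin{equation}\label{globalPhi}
\Phi(\eta a)=\sum_{n/c=a}B(n)\frac{S(n^2,1;c)}c\,e\Big(\frac{2\eta n}c\Big),
\qquad a\in\Q_+ .
\end{equation}

Put $E_\lambda=\sum_{n\geqslant0}\mathsf s_{(2n,0,-\lambda)}(x)$. The local factor
of $D(l)$ is $p^{-\lambda}E_\lambda$, where $\lambda=v(l)$. For $b\in\Q_p^\times$
define
\[
\Psi_p(b)=\sum_{\substack{\lambda,\rho,\nu\geqslant0\\ \lambda+2\rho-2\nu=v(b)}}
\frac{E_\lambda(pe_3)^\nu}{p^{\lambda+\rho}}
\sum_{\substack{y\bmod p^\nu\\ y^2\equiv bp^{2\nu-2\rho}\,(p^\nu)}}
\psi(p^{\rho-\nu}y).
\]
Factor $W_r(l;c)$ by the Chinese remainder theorem, and multiply $y$ at each $p$ by
the unit part of $r/c$. We find that $\Psi=\prod_p\Psi_p$ satisfies
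\begin{equation}\label{globalPsi}
\Psi(\pm b)=\sum_{lr^2/c^2=b}\frac{D(l)W_r(\pm l;c)}{r\,c^{3s-1}},
\qquad b\in\Q_+ .
\end{equation}

\subsection{The local identity}

For a quasi-character $\chi$ of $\Q_p^\times$, put
\[
X=\chi(p),\qquad X'=\frac1{pX},\qquad Y=\frac1{pX^2},
\]
and assume that $|Y|<1$. Define the Mellin transforms
\[
\wt\Phi_p(\chi)=\int\Phi_p(a)\chi(a)d^\times a,\qquad
\wt\Psi_p(\chi^{-1})=\int\Psi_p(b)\chi^{-1}(b)d^\times b
\]
by summing over the shells on which $v$ is constant. For unramified $\chi$, they
converge when $|x_jX|<1$ and when $|X'/x_j|<1$ respectively, and we extend them as
rational functions of $X$. The next two lemmas hold for every $p$, including $p=2$.

\begin{lem}\label{lem:ram}
Let $\chi$ have conductor $p^n$ with $n\geqslant1$. Put
\[
\gamma(\chi)=\int_{v(a)=-n}\psi(a)\chi^{-1}(a)da,\qquad
I(\chi)=\int_{p^{-n}\Z_p}\psi(y)\chi^{-2}(y)dy .
\]
Then
\[
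\chi(-1)\gamma(\chi)^3\,\wt\Phi_p(\chi)
=e_3^{-n}\,\wt\Psi_p(\chi^{-1})=\frac p{p-1}B_0I(\chi).
\]
\end{lem}

\begin{proof}
The integral of $\psi\chi^{\pm1}$ over a shell other than $v=-n$ vanishes, and
$\int_{v=-n}\psi(a)\chi(a)da/|a|=\chi(-1)/\gamma(\chi)$. Integrating first over
$a$, we obtain
\[
\wt\Phi_p(\chi)=\frac p{p-1}\frac{\chi(-1)B_0}{\gamma(\chi)}\,J,\qquad
J=\int_{\Z_p^\times}\chi(x)\chi^{-2}(1+x)dx .
\]
By the same facts and the substitution $y=a(1+x)$,
\begin{equation*}
\begin{split}
\gamma(\chi)J&=\int_{v(a)=-n}\int_{\Z_p}\psi(ax)\chi^{-1}(a)\chi^{-2}(1+x)\,dx\,da\\
&=I(\chi)\int_{v(a)=-n}\psi(-a)\chi(a)\frac{da}{|a|}=\frac{I(\chi)}{\gamma(\chi)} .
\end{split}
\end{equation*}
This proves the formula for $\wt\Phi_p$, which is the analogue of \eqref{WS}.

For $\wt\Psi_p$, fix $\lambda,\rho,\nu$, replace the sum over $y$ by
$p^\nu\int_{\Z_p}dy$, and integrate first over $l=bp^{2\nu-2\rho}$. If
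$\lambda\geqslant\nu$, the congruence does not involve $l$, and the integral
vanishes. Otherwise $\lambda=2i$, $v(y)=i$, and $l$ runs over
$y^2(1+p^{\nu-2i}\Z_p)$. The integral of $\chi^{-1}$ over this set is
$\frac p{p-1}p^{2i-\nu}\chi^{-2}(y)$ if $\nu-2i\geqslant n$, and is $0$ otherwise.
Taking $p^{\rho-\nu}y$ as the new variable, we get
\[
\wt\Psi_p(\chi^{-1})=\frac p{p-1}\sum_{i\geqslant0}\,\sum_{\nu\geqslant2i+n}
E_{2i}e_3^\nu\sum_{\rho\geqslant0}\int_{v(y)=i+\rho-\nu}\psi(y)\chi^{-2}(y)dy .
\]
We have $i-\nu\leqslant-n$, and the shells with $v(y)<-n$ contribute nothing. So
the sum over $\rho$ is $I(\chi)$. Finally
$\sum_iE_{2i}e_3^{2i}=(1-e_3^2)/\Delta=(1-e_3)B_0$, by \eqref{U} below with $T=0$.
\end{proof}

\begin{lem}\label{lem:unram}
Let $\chi$ be unramified. Then
$P(X)\wt\Phi_p(\chi)=Q(X')\wt\Psi_p(\chi^{-1})=N_p(X)$, where
\begin{equation}\label{Np}
\Delta N_p(X)=\frac{(1+pe_3X^2)P(X')}{1-Y}-\frac{pe_3(p+e_3)X^2Q(X')}{p-1}.
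\end{equation}
\end{lem}

\begin{proof}
For $j\geqslant1$, the mean of $\Phi_p/B_0$ over the shell $v=-j$ is
$\frac p{p-1}(m_j-m_{j-1}/p)$, where $m_j$ is the volume of
$\{x\in\Z_p^\times:p^j\mid(1+x)^2\}$. This mean is $1/(p^2-p)$ for $j=1$, is
$p^{-j/2}$ for even $j$, and is $0$ otherwise. Summing the shells $v\geqslant0$ by
\eqref{B01} and the recurrence, we obtain
\begin{align*}
\Delta P(X)\wt\Phi_p(\chi)={}&(1+e_3)(1-e_3X^2)+(e_2-e_1e_3)X\\
&-\frac1p\Big(e_1+e_2-(1+e_3)\big((e_2+e_3)X-e_3X^2\big)\Big)\\
&+(1+e_3)P(X)\Big(\frac{X'}{p-1}+\frac Y{1-Y}\Big).
\end{align*}
This expression and \eqref{Np} are both affine in $(e_1,e_2)$. Using $XY=X'$, one
checks that in both the coefficients of $e_1$ and $e_2$ are
\[
-\frac{X'+e_3X}{1-Y}-\frac{p+e_3}{p(p-1)}\qquad\text{and}\qquad
\frac{e_3+Y}{p(1-Y)}+\frac{(p+e_3)X}{p-1},
\]
and that in both the remaining term is
\[
\frac{1+e_3}{(p-1)(1-Y)}
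\Big(p-1+e_3-pe_3X^2+\Big(1-e_3+\frac{e_3}p\Big)X'-pX'^3\Big).
\]
This proves the formula for $\wt\Phi_p$.

Next put $U_j=\sum_{i\geqslant0}e_3^{2i}E_{2i+j}$. This is the sum of
$\mathsf s_{(a,b,-j)}(x)$ over even $a\geqslant b\geqslant0$. The sum of
$\mathsf s_{(a,b)}(x,y)$ over these pairs is $((1-x^2)(1-xy)(1-y^2))^{-1}$. Hence
Weyl's formula gives
$\Delta U_j=\sum_ix_i^{-j}P(x_i)\prod_{k\neq i}(1-x_i/x_k)^{-1}$. By partial
fractions,
\begin{equation}\label{U}
\Delta\sum_{j\geqslant0}U_jT^j=\frac{P(T)}{Q(T)}-e_3^2 .
\end{equation}
Now
\[
\wt\Psi_p(\chi^{-1})=\sum_{\lambda,\rho,\nu\geqslant0}
E_\lambda X'^\lambda Y^\rho(pe_3X^2)^\nu\,w(\lambda,\rho,\nu),
\]
where $w(\lambda,\rho,\nu)$ is the mean, over the shell, of the inner sum in the
definition of $\Psi_p$.

If $\lambda\geqslant\nu$, then
$w=p^{\lfloor\nu/2\rfloor}\mathbf 1_{\rho\geqslant\lfloor\nu/2\rfloor}$. Sum over
$\rho$, write $\lambda=\nu+j$, and separate even and odd $\nu$. By \eqref{U}, these
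terms contribute to $\Delta(1-Y)\wt\Psi_p(\chi^{-1})$ the amount
\[
\Delta\sum_{j\geqslant0}(U_j+e_3XU_{j+1})X'^j
=(1+pe_3X^2)\frac{P(X')}{Q(X')}-e_3^2-pe_3X^2 .
\]
If $\lambda<\nu$, then $w=0$ unless $\lambda=2i$. In that case $w$ is the Ramanujan
sum $S(p^\rho,0;p^{\nu-i})$ divided by $(p-1)p^{\nu-2i-1}$. For $m\geqslant1$ we
have $\sum_\rho Y^\rho S(p^\rho,0;p^m)=X^{-2m}(1-X^2)/(1-Y)$. So these terms
contribute
\[
\frac p{p-1}(1-X^2)\,\Delta\sum_{2i<\nu}E_{2i}e_3^\nu
=\frac p{p-1}(1-X^2)e_3(1+e_3).
\]
The two contributions add up to
$(1+pe_3X^2)P(X')/Q(X')+e_3(p+e_3)(1-pX^2)/(p-1)$, which is
$\Delta(1-Y)N_p(X)/Q(X')$.
\end{proof}

\subsection{Conclusion}

The group of finite id\`eles is $\Q_+\times\widehat\Z^\times$. A primitive
Dirichlet character $\chi$ modulo $q$ defines a character $\prod_p\omega_p$ of this
group, trivial on $\Q_+$, with $\omega_p(p)=\chi(p)$ for $p\nmid q$. Put
$\chi_p=\omega_p|\cdot|_p^u$. Fourier expansion on $\widehat\Z^\times$ gives
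\begin{align}
\sum_{a\in\Q_+}\Phi(\eta a)a^{-u}&=\sum_\chi\chi(\eta)\prod_p\wt\Phi_p(\chi_p),
&&\Re u=2-\sigma,\label{left}\\
\sum_{b\in\Q_+}\Psi(\pm b)b^{u}&=\sum_\chi\chi(\pm1)\prod_p\wt\Psi_p(\chi_p^{-1}),
&&\Re u=-1-\sigma.\label{right}
\end{align}
To justify the rearrangements, note that a term of modulus $c$ in
\eqref{globalPhi} or \eqref{globalPsi} involves at most $c$ characters. By
\eqref{boundB} and \eqref{boundD}, the expanded sums are dominated by
$\sum n^{-3/2+\varepsilon}c^{3-\sigma}$ and
$\sum l^{-3/2+\varepsilon}r^{-2}c^{5-\sigma}$ respectively.

By Lemma \ref{lem:unram},
\[
\prod_p\wt\Phi_p(\chi_p)=L(s+u,F\times\chi)
\prod_{p\nmid q}N_p\big(\chi(p)p^{-u}\big)\prod_{p\mid q}\wt\Phi_p(\chi_p).
\]
Consider the strip $-1-\sigma\leqslant\Re u\leqslant2-\sigma$. There
$N_p=1+O(p^{-2})$ by \eqref{Np}. In Lemma \ref{lem:ram} we have
$|\gamma(\chi_p)|=p^{n(1/2-\Re u)}$ and $|I(\chi_p)|\leqslant p^{n(1-2\Re u)}$, so
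the last product is $O(q^{3/2-\sigma+\varepsilon})$. Away from its poles, the
$L$-function is $O((q(1+|s+u|))^{9/2})$. Since $\sigma\geqslant10$, the sum over
$\chi$ in \eqref{left} converges absolutely throughout the strip, with polynomial
growth in $u$.

The left side of \eqref{summation} is the integral of \eqref{left} against
$\wt\phi(u)du/2\pi i$. Move the contour to $\Re u=-1-\sigma$. Poles occur only for
Eisenstein $F$ and trivial $\chi$, at $u=1-s_j$. At $u=1-s_1$ we have $X'=x_1$ and
$Q(X')=0$, so
\[
N_p=\frac{1+x_2x_3/(px_1)}{(1-px_1^2)(1-x_2^2)(1-x_3^2)(1-x_2x_3)} .
\]
The residue of $L(s+u,F)$ is $\zeta(1-s_1+s_2)\zeta(1-s_1+s_3)$. Together these
give the sum over $j$ in \eqref{summation}.

On the new line we use $\prod_{p\mid q}\gamma(\chi_p)=\tau(\chi)q^{-u}$. Then
\eqref{twistFE} and Lemmas \ref{lem:ram} and \ref{lem:unram} yield
\[
\prod_p\wt\Phi_p(\chi_p)
=\big(G_+(s+u)+\chi(-1)G_-(s+u)\big)\prod_p\wt\Psi_p(\chi_p^{-1}).
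\]
By \eqref{right}, the integral equals
$\sum_\pm\sum_{b\in\Q_+}\Psi(\pm b)\phi_{\pm\eta}(b)$. In view of
\eqref{globalPsi}, this proves Theorem \ref{thm:sum}.

\section{The moment to the right of the critical strip}

Write $M(s,F;h)=\mathscr A_\delta(L(s,F\times\Sym^2f);h)$. From now on $\sigma$ is
a fixed, sufficiently large absolute constant.

\begin{prop}\label{prop:right}
For $\Re s=\sigma$ and $|s|\ll\log K$ we have
\begin{equation*}
\begin{split}
M(s,F;h)={}&\frac K2\wt h(1)Z(s,F)
+\frac K2\sum_{j=1}^3\int_0^\infty h^*(y)
\frac{\mathscr Z(\bs^{(j)};Ky)}{(Ky)^{3s}g(s,F)}dy\\
&+C(s,F)K^{2-3s}\wt h(2-3s)+O(K^{3/2-3\sigma+\varepsilon}),
\end{split}
\end{equation*}
where the sum over $j$ is omitted if $F$ is cuspidal.
\end{prop}

\begin{proof}
Insert \eqref{defB} and apply Lemma \ref{lem:trace} with $A=3\sigma$. By
\eqref{boundB}, the diagonal gives the first term. Then apply Theorem
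\ref{thm:sum} with $\phi(a)=V_\eta(a/K^2;h^*)$, and sum over $\eta$.

By \eqref{mellinV}, the $j$-th polar term is
$K^{2-2s_j}\wt{h^*}(2-2s_j)Z(\bs^{(j)})$ times
\begin{equation*}
\begin{split}
2\sqrt\pi(8\pi)^{s_j-1}\Gamma(s_j-\tfrac12)&\cos\vartheta(1-s_j)
\frac{\zeta(2s_j-1)}{\zeta(2-2s_j)}\\
&=(2\pi)^{3s_j-2}\Gamma(1-s_j)\cos\vartheta(1-s_j)
=\frac{g(\bs^{(j)})}{2g(\bs)} .
\end{split}
\end{equation*}
Here we used the functional equation of $\zeta$, and then the duplication and
reflection formulae. This gives the second term.

The dual sum equals
\[
\sum_\pm\sum_{l,r\geqslant1}\frac{D(l)}r\,\frac1{2\pi i}\int_{(-\sigma-1)}
H_\pm(u)\wt{h^*}(2u)(K^2lr^2)^u\,\mathscr W_r(\pm l;3s+2u-1)\,du,
\]
where
\begin{equation*}
\begin{split}
H_\pm(u)={}&8\sqrt\pi(8\pi)^{-u}(2\pi)^{3s+3u-3}\Gamma(\tfrac12-u)
\prod_j\Gamma(1-s_j-u)\\
&\times\Big(\cos\vartheta(u)\prod_j\sin\frac{\pi(s_j+u)}2
\pm\sin\vartheta(u)\prod_j\cos\frac{\pi(s_j+u)}2\Big).
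\end{split}
\end{equation*}
The functions $H_\pm$ are holomorphic for $\Re u\leqslant-\sigma-1$, and grow
polynomially in $|s|$ and $|u|$ in vertical strips. Move the contour to
$\Re u=\frac34-\frac32\sigma+\frac13\varepsilon$. By \eqref{boundD} and Proposition
\ref{prop:weyl}, the sums over $l$ and $r$ converge absolutely on this line,
because $\sigma$ is large. The new integrals therefore contribute
$O(K^{3/2-3\sigma+\varepsilon})$.

We cross a pole only at $u_0=1-\frac32s$, for the sign $+$ and $l=m^2$. The residues
add up to
\[
\frac{H_+(u_0)}{\zeta(2)}K^{2-3s}\wt{h^*}(2-3s)
\sum_{m,n\geqslant1}\frac{A(n^2,m^2)}{(mn^2)^s}
\sum_{r\geqslant1}\frac1{r^{3s-1}}\sum_{d\mid r}\frac1d .
\]
The sum over $r$ is $\zeta(3s-1)\zeta(3s)$. The sum over $m,n$ is
$L(s,\Sym^2\wt F)/\zeta(3s)$, by the identity $\Delta U_0=1-e_3^2$ applied to the
variables $\alpha_j(p)^{-1}p^{-s/2}$.

To evaluate $H_+(u_0)$, put $\theta_j=\frac\pi2(\frac s2-\mu_j)$ and
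$\Theta=\sum_j\theta_j=\frac34\pi s$, so that $\Theta-\theta_j=\frac\pi2s_j$. For
$\delta=1$ and $\delta=0$ respectively, the last factor of $H_+(u_0)$ is
\begin{align*}
\cos\Theta\prod_j\cos\theta_j+\sin\Theta\prod_j\sin\theta_j
&=\prod_j\cos(\Theta-\theta_j),\\
\sin\Theta\prod_j\cos\theta_j+\cos\Theta\prod_j\sin\theta_j
&=\frac14\sum_j\sin2(\Theta-\theta_j).
\end{align*}
In both cases this is $t_\delta(s,F)$. Hence the residues give
$C(s,F)K^{2-3s}\wt{h^*}(2-3s)$. Replacing $h^*$ by $h$ here costs
$O(K^{-3\sigma+\varepsilon})$.
\end{proof}

\section{Proof of Theorems \ref{thm:cubic} and \ref{thm:cusp}}

Fix a small $\varepsilon>0$. We first evaluate $M(s_0,F;h)$ slightly away from the
center. For cuspidal $F$, take $s_0=\frac12+z$ with $|z|=\varepsilon$. For
Eisenstein $F$, choose $s_0$ and the $\mu_j$ so that $s_0+\mu_j=\frac12+z_j$ with
$|z_j|=j\varepsilon$. All estimates will be uniform in $z$ and in the $z_j$.

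Consider the poles, in the variable $s$, of the following functions:
\begin{enumerate}
\item $g(s,F)C(s,F)$ and the completed $L$-function of $F$;
\item $\mathscr Z(s,F;x)$, for $\frac16<\Re s\leqslant\sigma$;
\item $\mathscr Z(\bs^{(j)};x)$, for
$-\frac12+11\varepsilon\leqslant\Re s\leqslant\sigma$, if $F$ is Eisenstein.
\end{enumerate}
In (2) and (3) the zeta function in the denominator has no zero, so these poles are
finite in number. Those near $s=\frac12$ satisfy $2s=1$ in the cuspidal case, and
$s_i+s_j=1$ for some $i\leqslant j$ in the Eisenstein case. Thus all of them are at
distance at least $\varepsilon/2$ from $s_0$. The same holds for $\wt F$ and
$1-s_0$.

As in \cite{Yo}, we remove these poles by the choice of the weight in the
approximate functional equation. Let $G(s)$ be $e^{s^2}$ times a polynomial, chosen
so that $G(s_0)=1$, $G(s)$ cancels the poles above for $F$, and $G(1-s)$ cancels
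those for $\wt F$. By \eqref{RSFE},
\begin{equation}\label{AFE}
\begin{split}
\Lambda(s_0,F\times\Sym^2f)={}&\frac1{2\pi i}\int_{(\sigma)}
\Lambda(s,F\times\Sym^2f)\frac{G(s)\,ds}{s-s_0}\\
&+\frac1{2\pi i}\int_{(\sigma)}
\Lambda(s,\wt F\times\Sym^2f)\frac{G(1-s)\,ds}{s-1+s_0}.
\end{split}
\end{equation}
If both $f$ and $F$ are Eisenstein series, there are further residues at
$|\Im s|\asymp K$, which are negligible by the decay of $G$. For the same reason we
may truncate the integrals at $|\Im s|=\log K$, and ignore horizontal segments at
this height.

For $F'\in\{F,\wt F\}$ define
\[
h_{s,F'}(y)=h(y)\,\frac{L_\infty(s,F';Ky)}{L_\infty(s_0,F;Ky)}\cdot
\frac{K^{3s_0}g(s_0,F)}{K^{3s}g(s,F')} .
\]
This is holomorphic for $|s|\ll\log K$. By \eqref{stirling} and Cauchy's estimates
in $y$,
\begin{equation}\label{hs}
h_{s,F'}(y)=h(y)y^{3(s-s_0)}+O(K^{-1+\varepsilon})
\end{equation}
in every $C^N$ norm. Divide \eqref{AFE} by $L_\infty(s_0,F;\kappa_f)$ and average
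over $f$. Then $M(s_0,F;h)$ is given by the two truncated integrals, with
$\Lambda(s,F'\times\Sym^2f)$ replaced by
\[
K^{3(s-s_0)}\frac{g(s,F')}{g(s_0,F)}M(s,F';h_{s,F'}).
\]
We insert Proposition \ref{prop:right} and treat its terms in turn.

The error term contributes
$O(K^{3(\sigma-\Re s_0)}K^{3/2-3\sigma+\varepsilon})=O(K^{O(\varepsilon)})$.

In the diagonal term, the power of $K$ is $K^{1+3(s-s_0)}$. We move the contours to
$\Re s=\frac16+\varepsilon$. In the $j$-th polar term, the power of $K$ has modulus
$K^{\Re s+1/2+O(\varepsilon)}$. We move the contours to
$\Re s=-\frac12+11\varepsilon$. The shifted integrals are $O(K^{O(\varepsilon)})$.
By the choice of $G$, the only poles crossed are $s=s_0$ in the first integral and
$s=1-s_0$ in the second. In the residues we use \eqref{hs} and $h^*=h+O(K^{-2})$.
The first integral then gives the terms of \eqref{recipe} in which at most one
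coordinate is reflected, and the second gives those in which at least two are. For
cuspidal $F$, they give the terms $(s_0,F)$ and $(1-s_0,\wt F)$.

In the term containing $C$ we stay on the line $\Re s=\sigma$ and use \eqref{hs},
at a cost of $O(K^{-1/2+O(\varepsilon)})$. The dependence on $K$ and $h$ then
factors out. After completing the integrals, we obtain
$K^{2-3s_0}\wt h(2-3s_0)/g(s_0,F)$ times
\[
\frac1{2\pi i}\int_{(\sigma)}g(s,F)C(s,F)\frac{G(s)\,ds}{s-s_0}
+\frac1{2\pi i}\int_{(\sigma)}g(s,\wt F)C(s,\wt F)\frac{G(1-s)\,ds}{s-1+s_0}.
\]
By Lemma \ref{lem:sym} and the residue theorem, this sum is $g(s_0,F)C(s_0,F)$.

Altogether we have proven
\begin{equation*}
M(s_0,F;h)=\frac K2\int_0^\infty h(y)\mathscr P(s_0,F;Ky)\,dy
+C(s_0,F)K^{2-3s_0}\wt h(2-3s_0)+O(K^{O(\varepsilon)}).
\end{equation*}
The left side and the two main terms are holomorphic in $z$, or in $(z_1,z_2,z_3)$,
near the origin. Taking the mean value over the circle, or over the torus, we obtain
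the same formula at the center. As $\varepsilon$ is arbitrary, this is Theorem
\ref{thm:cusp} for cuspidal $F$.

In the Eisenstein case, at $\mu_1=\mu_2=\mu_3=0$ we have
$L(s,F\times\Sym^2f)=L(s,\Sym^2f)^3$ and $L(s,\Sym^2\wt F)=\zeta(s)^6$. At
$s=\frac12$ we have $t_1=2^{-3/2}$ and $t_0=\frac34$. Hence \eqref{defC} takes the
value $c_\delta$, and Theorem \ref{thm:cubic} follows.

\end{document}
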